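\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ms}[1]{{\mathsf #1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Anomalous conduction in an anharmonic steady state]
{Anomalous heat conduction in the steady state of an anharmonic Hamiltonian lattice field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hamiltonian lattice field of Bernardin and Stoltz on $N$ sites, placed between two Langevin baths at different temperatures and perturbed by a local noise which conserves energy and volume. The potential is any uniformly convex polynomial, for instance a convex Fermi--Pasta--Ulam potential. We prove that the thermal conductivity of the steady state is at least of order $N^{1/50}$, so that Fourier's law fails. The anharmonicity, the noise and the two temperatures are fixed, and none of them is assumed small. The result is unconditional if the intensity of the noise grows fast enough at large energies. For a constant intensity it holds under a moment bound on the steady state. The proof shows that a small entropy production would let sound waves cross the chain, and that this contradicts the fluctuation relation.
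\end{abstract}

\maketitle

\section{Introduction}

A chain of $N$ oscillators whose ends are held at temperatures $T_L\neq T_R$ settles into a steady state with an energy current $J_N$. According to Fourier's law, the conductivity
\begin{equation}\label{eq:kappa}
\kappa_N=\frac{N J_N}{T_L-T_R}
\end{equation}
should have a finite limit. Simulations of unpinned Fermi--Pasta--Ulam (FPU) chains show instead that it grows like a power of $N$, see \cite{BLR,LLP}. For harmonic chains the steady state can be computed: $\kappa_N$ is of order $N$ without noise \cite{RLL}, and the analysis of \cite{LMP} gives the order $\sqrt N$ with a noise conserving energy and momentum. For anharmonic chains, general results such as \cite{EPR} give the sign of the current but not its dependence on $N$.

Much of the rigorous work on anomalous transport concerns closed systems in equilibrium. For harmonic interactions with a conservative noise, the Green--Kubo integral diverges \cite{BBO} and energy follows a fractional heat equation \cite{BGJ,JKO}. Bernardin, Gon\c calves, Jara and Simon found the crossover from this equation to normal diffusion \cite{BGJS}, and showed that the fractional behaviour survives a vanishing anharmonicity \cite{BGJS2}. Thermal boundaries are added to the harmonic theory in \cite{KO}. At fixed anharmonicity, Green--Kubo lower bounds were proved for the exponential potential in \cite{BG}, and derived for general systems under clustering assumptions in \cite{D}. These equilibrium bounds are not known to imply a lower bound on \eqref{eq:kappa}.

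Here we bound \eqref{eq:kappa} itself, for the anharmonic version of the model of \cite{BGJS}. The Hamiltonian part was introduced by Bernardin and Stoltz \cite{BS}, who observed its anomalous conduction numerically. Spohn and Stoltz \cite{SS} developed its fluctuating hydrodynamics, and left the steady state with open boundaries as a challenge.

\subsection*{The stationary current}
Our main result, Theorem \ref{theo}, states that
\[
\kappa_N\geq cN^{1/50}
\]
for every uniformly convex polynomial potential and every pair $T_L\neq T_R$. To our knowledge, this is the first proof that the steady-state conductivity of an anharmonic chain diverges.

The result has three limitations. First, the exponent is not sharp: the predictions of \cite{SS} correspond to $1/3$ for a generic potential. Second, to control very hot configurations we let the intensity of the noise grow like a large power of the local energy, although it may be constant up to any prescribed energy. For a constant intensity we must assume a moment bound (Theorem \ref{theo2}). Third, Lemma \ref{lem:sound} uses the fact that the model has a single sound mode. The Newtonian FPU chain, which has two, is not covered.

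\subsection*{A sketch of the proof}
The entropy production $\sigma$ is proportional to $J_N$. Suppose that $\sigma\leq N^{-0.98}$. On a time window of length of order $N$, the stationary trajectory then has relative entropy $O(N^{0.02})$ with respect to a time-reversed dynamics. We use this fact twice.

The first use is to obtain local equilibrium, around an unknown and possibly random temperature profile which hardly moves during the window. The errors in the currents are smaller than $N^{-1/2}$, the size of thermal fluctuations. This is enough to follow about $N^{0.02}$ sound pulses from one end of the chain to the other. Each pulse yields an identity between boundary terms,
\[
\ms M^+\approx-\ms M^-,
\]
where $\ms M^+$ is a martingale for the dynamics and $\ms M^-$ is a martingale for the reversed dynamics.

The second use is to compare the statistics of these two martingales. We take slightly more pulses than the relative entropy, so that both families must look like typical Gaussian samples. But their variances differ by $2(T_R-T_L)$, which is a contradiction.

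That long sound waves carry the excess heat is the usual physical explanation of the anomaly \cite{LLP}, and several of our tools are classical. The fluctuation relation is that of \cite{LS,MNV}. Entropy production was used to control steady states in \cite{ELS,BO}. Forward and backward martingales come from \cite{LZ}. Our replacement of products is modelled on the second-order Boltzmann--Gibbs principle \cite{GJ,GJS}, and we identify Gibbs measures through Stein's equation \cite{St}.

Section \ref{sec:prel} defines the model and states the results. Section \ref{sec:mart} contains the martingale estimates and Section \ref{sec:tight} the a priori bounds. Local equilibrium is proved in Section \ref{sec:le}, and Section \ref{sec:wave} concludes. Two appendices collect finite-dimensional computations.

\section{Preliminaries}\label{sec:prel}

\subsection{The model}
Let $V$ be a polynomial of degree $p\geq 2$ with $V''\geq v_0>0$, normalized by $V(0)=V'(0)=0$. An example is $V(r)=r^2/2+ar^3/3+br^4/4$ with $a^2<3b$. We write $w=V'$. For $\eta\in\bb R^N$ we set $V_x=V(\eta_x)$, $w_x=w(\eta_x)$ and $w_0=w_{N+1}=0$. The \emph{energy} is $H=\sum_xV_x$ and the \emph{volume} is $\sum_x\eta_x$.

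Let $\partial=\{1,N\}$, $T_1=T_L>0$, $T_N=T_R>0$ and $\lambda>0$. The generator is
\[
\mc L=\mc A+\sum_{x=2}^{N-1}c_x\,\mc X_x^2+\lambda\sum_{x\in\partial}\big(T_x\partial_x^2-w_x\partial_x\big),
\qquad \mc A=\sum_{x=1}^N(w_{x+1}-w_{x-1})\partial_x,
\]
where $\partial_x=\partial/\partial\eta_x$ and
\[
\mc X_x=(w_{x+1}-w_x)\partial_{x-1}+(w_{x-1}-w_{x+1})\partial_x+(w_x-w_{x-1})\partial_{x+1}.
\]
The field $\mc X_x$ conserves $\eta_{x-1}+\eta_x+\eta_{x+1}$ and $E_x=V_{x-1}+V_x+V_{x+1}$. The intensity is $c_x=c(E_x)$, where $c$ is smooth and, for some $\alpha\geq0$,
\[
C^{-1}(1+E)^\alpha\leq c(E)\leq C(1+E)^\alpha .
\]
If even and odd coordinates are read as stretches and momenta, $\mc A$ describes a chain of oscillators whose kinetic and potential energies are both $V$. For quadratic $V$ and constant $c$, the bulk dynamics is that of \cite{BGJS} without the noise which destroys the volume.

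The fields $\mc A$ and $\sqrt{c_x}\mc X_x$ are divergence free and conserve $H$. Thus
\begin{equation}\label{eq:lyap}
\mc LH=\lambda\sum_{x\in\partial}\big(T_xV''(\eta_x)-w_x^2\big)\leq C-\tfrac\lambda2(w_1^2+w_N^2),
\end{equation}
and the diffusion does not explode.

\subsection{Steady states}
Let $\mu$ be a stationary probability measure, with expectation $\av{\cdot}$. Since $V''>0$, the field $\partial_1$ and its successive brackets with the drift span $\bb R^N$. By H\"ormander's theorem, $\mu$ has a smooth density $f$. Applying \eqref{eq:lyap} to concave truncations of $H$ gives $\av{w_1^2+w_N^2}\leq C$, uniformly in $N$. The \emph{current} is the mean power received from the left bath, and $\sigma$ is the \emph{entropy production}:
\[
J_N=\lambda\av{T_LV''(\eta_1)-w_1^2},\qquad \sigma=\Big(\frac1{T_R}-\frac1{T_L}\Big)J_N .
\]

\begin{theorem}\label{theo}
There is $\alpha_0$, depending only on $p$, such that the following holds for $\alpha\geq\alpha_0$ and $T_L\neq T_R$. Stationary measures exist. For all large $N$, every stationary measure satisfies
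\begin{equation}\label{eq:main}
\kappa_N\geq\frac{T_LT_R}{(T_L-T_R)^2}\,N^{1/50}.
\end{equation}
\end{theorem}

\begin{theorem}\label{theo2}
Let $\alpha\geq0$ be arbitrary and $T_L\neq T_R$. There is $q=q(p,\alpha)$ such that \eqref{eq:main} holds, for large $N$, along every sequence of stationary measures with $\sup_N\max_x\av{|\eta_x|^q}<\infty$.
\end{theorem}

Inequality \eqref{eq:main} says that $\sigma\geq N^{-0.98}$. We therefore assume that
\begin{equation}\label{eq:hyp}
\sigma\leq N^{-0.98}
\end{equation}
along a sequence $N\to\infty$, and look for a contradiction.

\subsection{Scales and conventions}
Put $M=N^\eps$. We write $X\lesssim Y$ if $X\leq CM^{C'}Y$, where $C$ does not depend on $N$ and \emph{$C'$ depends only on $p$}. The proof works for all $0<\eps\leq\eps_0(p)$. We take $\eps=1/(2\alpha)$ for Theorem \ref{theo}, which determines $\alpha_0$, and $\eps=\eps_0$ for Theorem \ref{theo2}. Omitting integer parts, we use the scales
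\begin{gather*}
k=N^{0.66},\qquad m=N^{0.73},\qquad K=MN^{0.02},\\
\ell=N/K,\qquad t_*=(2+v_0^{-1})N .
\end{gather*}
A family of smooth functions $g$ of at most three variables is \emph{tame} if each derivative satisfies $|\partial^sg(r)|\leq C_s(M+|r|)^{C'_s}$, with $C_s'$ depending only on $s$ and $p$.

Let $\nu_T$ be the probability on $\bb R$ with density proportional to $e^{-V/T}$, and let $\mathfrak e(T)=\nu_T(V)$. The following lemma is proved in Appendix \ref{app:stein}.

\begin{lemma}\label{lem:stein}
Let $0<T\lesssim1$ and let $g$ be a tame function of one variable.
\begin{enumerate}
\item The equation $w\theta-T\theta'=g-\nu_T(g)$ has a tame solution. The first two derivatives of $T\mapsto\nu_T(g)$ are $\lesssim 1$ in absolute value.
\item We have $\mathfrak e(0+)=0$ and $\mathfrak e'\geq C^{-1}$.
\item There are functions $\ms a,\ms b$ of $T$ with $|\ms a|\leq C$, $|\ms a'|\lesssim1$ and $0\leq\ms b\leq v_0^{-1}$, such that the solution $\theta_T$ for $g(r)=r-\ms a(T)V(r)-\ms b(T)w(r)$ satisfies $\nu_T(\theta_T)=\nu_T(\theta_T')=0$.
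\end{enumerate}
\end{lemma}

The sound mode is $\eta-\ms aV$, and it travels to the left with speed $2/\ms b$.

\section{Martingale decompositions}\label{sec:mart}

\subsection{Time reversal}
With $\mathbf e_x$ the coordinate vectors, the process solves
\begin{equation}\label{eq:sde}
d\eta=\mc A\,dt+\sum_{x=2}^{N-1}\sqrt{2c_x}\,\mc X_x\circ dB_x+\sum_{x\in\partial}\mathbf e_x\,dU_x .
\end{equation}
Set $B_x^\pm=B_x$ in the bulk. For $x\in\partial$, define $B_x^\pm$ by
\begin{equation}\label{eq:Bpm}
\sqrt{2\lambda T_x}\,dB_x^\pm=dU_x\pm\lambda w_x\,dt .
\end{equation}
The heat received from the bath at $x$ is $Q_x(t)=\int_0^tw_x\circ dU_x$.

Let $\bb P$ be the law on $[0,t_*]$ of our process started from a density $f$. Under $\bb P$ the $B_x^+$ are independent standard Brownian motions. Let $\bb Q$ be the law under which $\eta(t_*)$ has density $f$, equation \eqref{eq:sde} is solved backward in time, and the $B_x^-$, read backward from $t_*$, are standard Brownian motions, independent of each other and of $\eta(t_*)$.

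\begin{proposition}\label{prop:fr}
If $f$ is positive or stationary, then $\bb P\ll\bb Q$ and
\begin{equation}\label{eq:fr}
\Sigma:=\log\frac{d\bb P}{d\bb Q}=\log\frac{f(\eta(0))}{f(\eta(t_*))}-\sum_{x\in\partial}\frac{Q_x(t_*)}{T_x}.
\end{equation}
In the stationary case, $\bb E[Q_1(t_*)]=-\bb E[Q_N(t_*)]=J_Nt_*$ and $\bb E[\Sigma]=\sigma t_*$.
\end{proposition}

\begin{proof}
As a reference, solve \eqref{eq:sde} from Lebesgue measure, with $U_x$ a Brownian motion of variance $2\lambda T_x$. We localize by multiplying the bulk fields by a cutoff in $H$, which keeps them divergence free. The stochastic flow then preserves volume, and its inverse solves the backward Stratonovich equation \cite{K}. So under the reference measure, $\eta(t_*)$ also has Lebesgue distribution and is independent of $(B,U)$. By Girsanov's theorem, $\bb P$ has density
\[
f(\eta(0))\exp\sum_{x\in\partial}\Big(-\frac1{2T_x}\int w_x\,dU_x-\frac\lambda{4T_x}\int w_x^2\,dt\Big).
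\]
The density of $\bb Q$ is the same expression, with $f(\eta(t_*))$ in front and with the It\^o integral replaced by minus the backward It\^o integral. The ratio is \eqref{eq:fr}. Neither process explodes, by \eqref{eq:lyap}, so the cutoff can be removed.

If $Z_0,Z_1$ have the same law and $Z_0-Z_1$ has an integrable negative part, then $Z_0-Z_1$ is integrable and centered, as one sees by truncating $Z_0$ and $Z_1$. The $Q_x$ are integrable and $\bb E[e^{-\Sigma}]\leq1$. Hence this remark applies to $H$ and to $\log f$, which proves the last two claims.
\end{proof}

\subsection{Forward and backward martingales}
Let $\psi=(\psi_x(t,\eta))_{1\leq x\leq N}$ be deterministic, smooth in $\eta$ and piecewise smooth in $t$. Let $I^+(\psi)=\sum_x\int_0^{t_*}\psi_x\,dB_x^+$ be the forward It\^o integral, and let $I^-(\psi)$ be the backward It\^o integral against $B^-$. The half sum $\frac12(I^-+I^+)$ is the Stratonovich integral against $B_x$ in the bulk and against $U_x/\sqrt{2\lambda T_x}$ at the ends. The half difference is
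\[
\tfrac12(I^--I^+)=\int_0^{t_*}\dv\psi\,dt,
\]
where
\[
\dv\psi=\sum_{x=2}^{N-1}\sqrt{\tfrac{c_x}2}\,\mc X_x\psi_x+\sum_{x\in\partial}\sqrt{\tfrac{\lambda}{2T_x}}\,(T_x\partial_x-w_x)\psi_x .
\]

\begin{lemma}\label{lem:fb}
Let $I=\frac12(I^-\pm I^+)$ and $\Psi=\int_0^{t_*}|\psi|^2dt$. Then
\begin{equation}\label{eq:exp}
\bb E\big[e^{I-\Psi/2-\Sigma/2}\big]\leq1 .
\end{equation}
Consequently, for large $N$,
\begin{equation}\label{eq:path}
\bb P\Big(\Sigma\leq K,\ \Psi\leq2^K,\ |I|>C\sqrt{K(1+\Psi)}\Big)\leq e^{-2K}.
\end{equation}
In the steady state, if $\psi$ does not depend on time and $\dv\psi$ is integrable, then
\begin{equation}\label{eq:stat}
|\av{\dv\psi}|\leq\sqrt{\sigma\av{|\psi|^2}}.
\end{equation}
\end{lemma}

\begin{proof}
The variable $Z^+=e^{\pm I^+-\Psi/2}$ has mean at most one under $\bb P$, and $Z^-=e^{I^--\Psi/2}$ has mean at most one under $\bb Q$. The left side of \eqref{eq:exp} equals $\bb E[(Z^+)^{1/2}(Z^-e^{-\Sigma})^{1/2}]$, so the Cauchy--Schwarz inequality proves \eqref{eq:exp}.

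Apply \eqref{eq:exp} to $u\psi$, with $u=\pm2^{-j}\sqrt K$ and $0\leq j\leq K$. On $\{\Sigma\leq K\}$, all the inequalities $uI\leq u^2\Psi/2+3K$ hold outside an event of probability $2(K+1)e^{-5K/2}$. Choosing $2^j$ of order $\sqrt{1+\Psi}$ gives \eqref{eq:path}. Jensen's inequality in \eqref{eq:exp} and optimization over $u\in\bb R$ give \eqref{eq:stat}.
\end{proof}

\subsection{Transpositions}\label{ssec:trans}
The following facts are proved in Appendix \ref{app:orbit}.

\begin{lemma}\label{lem:orbit}
Apart from fixed points, the orbits of $\mc X_x$ are closed curves, with period $P\leq C(1+E_x)^{2/p-1}$. A transposition of two of the three coordinates maps each orbit onto itself and reverses time. There is $\omega(\delta)$, tending to $0$ with $\delta$, such that every orbit of sufficiently large energy spends at most a fraction $\omega(\delta)$ of its period in $\{V_y\leq\delta E_x\}$, for each $|y-x|\leq1$.
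\end{lemma}

Let $F$ be smooth and odd under such a transposition. It has mean zero on the orbits of the flow $\Phi_s$ of $\mc X_x$. Therefore $F=\dv\psi$, where $\psi$ has the single component
\begin{equation}\label{eq:prim}
\psi_x=\sqrt{\tfrac2{c_x}}\,\frac1P\int_0^Ps\,F\circ\Phi_s\,ds,\qquad |\psi_x|\leq C\sup_{\rm orbit}|F| .
\end{equation}
This $\psi$ is smooth away from the fixed points. Near them we insert a cutoff which is constant on orbits, and then remove it in \eqref{eq:exp} by Fatou's lemma. Hence \eqref{eq:path} applies to $\int F\,dt$, and \eqref{eq:stat} applies to $\av F$.

By duality, \eqref{eq:stat} shows that the numbers $\sigma_x=\int c_x(\mc X_x\sqrt f)^2d\eta$ have sum at most $\sigma$. Put $\sigma_1=\sigma_2$ and
\[
\gamma(E)=(1+E)^{\alpha+2-4/p}.
\]
Denote the average over the orbit by $[\,\cdot\,]_x$, and the composition of $f$ with the exchange of $\eta_x$ and $\eta_{x+1}$ by $f^{x,x+1}$. The Poincar\'e inequality on each orbit gives
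\begin{align}
\int\gamma(E_x)\big(\sqrt f-[\sqrt f]_x\big)^2d\eta&\leq C\sigma_x,\label{eq:poinc}\\
\int\gamma(V_x+V_{x+1})\big(\sqrt{f^{x,x+1}}-\sqrt f\big)^2d\eta&\leq C\sigma_x.\label{eq:hell}
\end{align}

\section{Tightness and moment bounds}\label{sec:tight}

\subsection{Existence of a steady state}
Let $\alpha>0$ and fix $N$. Proposition \ref{prop:fr} and \eqref{eq:exp} hold for any time horizon $t$. Start from $\nu_T^{\otimes N}$ with $T=\min(T_L,T_R)$. Then $\Sigma=\sum_{x\in\partial}(T^{-1}-T_x^{-1})Q_x$ has mean at most $Ct$. So the law averaged over $[0,t]$ satisfies \eqref{eq:stat} and \eqref{eq:hell}, with a constant in place of $\sigma$. By \eqref{eq:lyap}, its first marginal is tight as $t\to\infty$. By \eqref{eq:hell}, the square roots of the probabilities of $\{V_x\geq E\}$ and $\{V_{x+1}\geq E\}$ differ by at most $C\gamma(E)^{-1/2}$. Thus the averaged laws are tight, and their limit points are stationary.

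\subsection{Large energies}
Let $R=M^{60}$ and $\mc G=\{\max_x|\eta_x|\leq R\}$. Put
\[
\ms Z_x=c_x(1+w_{x-1}^4+w_x^4+w_{x+1}^4).
\]

\begin{proposition}\label{prop:apriori}
Under \eqref{eq:hyp} and the assumptions of either theorem,
\begin{align}
\av{(1+w_1^2+w_N^2)\one\{H>NM/2\}}&\lesssim N^{-0.48},\label{eq:M1}\\
\tfrac1N\textstyle\sum_x\av{\ms Z_x\one\{H\leq2NM\}}&\lesssim N^{1/2},\label{eq:M2}\\
\mu(\{H\leq2NM\}\setminus\mc G)&\leq CN^{-20}.\label{eq:M3}
\end{align}
\end{proposition}

\begin{proof}
For Theorem \ref{theo2} these bounds follow from the H\"older and Markov inequalities if $q$ is large. We turn to Theorem \ref{theo}, where $M^\alpha=N^{1/2}$.

\emph{The total energy.} For $x\in\partial$ let $b(L)=\av{w_x^2\one\{|\eta_x|\geq L\}}$. Use \eqref{eq:stat} with $\psi_x=w_x\zeta^2(\eta_x/L)$, where $0\leq\zeta\leq 1$ vanishes on $[-\frac12,\frac12]$ and equals one outside $[-1,1]$. For large $L$,
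\[
(w_x-T_x\partial_x)\psi_x\geq\tfrac12w_x^2\zeta^2-CL^{-2}\one\{|\eta_x|\geq L/2\},
\]
so that $b(L)\leq C\sigma+CL^{-2}b(L/2)$. By iteration, $b(L)\leq C\sigma+C_qL^{-q}$ for every $q$. In particular,
\begin{equation}\label{eq:tail}
\av{w_x^2\one\{V_x\geq M/4\}}\leq CN^{-0.98},\qquad x\in\partial .
\end{equation}
Let $g_x=(V_x-M/4)_+$, so that $g_x\leq CM^{1-\alpha}\gamma(V_x)$. By \eqref{eq:hell}, summed along the chain,
\[
\av{g_x}^{1/2}\leq\av{g_1}^{1/2}+C(N\sigma M^{1-\alpha})^{1/2}.
\]
Since $V\leq Cw^2$, we get $\av{g_x}\lesssim N^{-0.48}$, and so $\mu(H>NM/2)\lesssim N^{-0.48}$. Together with \eqref{eq:tail}, this proves \eqref{eq:M1}.

\emph{The energy of one site.} Let $\mc H=\{H\leq2NM\}$ and
\[
\pi(E)=\frac1N\sum_x\mu(V_x\geq E,\ \mc H).
\]
Fix a small $\delta>0$. Let $20M/\delta\leq E\leq2NM$ and $j=\lceil4NM/(\delta E)\rceil$. On $\mc H$, at most $j/2$ sites have energy above $\delta E$. For $x\leq N/2$ this gives
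\[
\mu(V_x\geq E,\ \mc H)\leq\frac2j\sum_{y=x+1}^{x+j}\mu(V_x\geq E,\ V_y\leq\delta E,\ \mc H).
\]
Move the large value from $x$ to $y-1$ by successive exchanges. By \eqref{eq:hell}, each probability on the right is at most
\[
2\mu(V_{y-1}\geq E,\ V_y\leq\delta E,\ \mc H)+\frac{Cj}{\gamma(E)}\sum_{z=x}^{x+j}\sigma_z .
\]
Let $z$ be the centre of a triple containing $y-1$ and $y$. By \eqref{eq:poinc} and Lemma \ref{lem:orbit}, the probability in the last display is at most
\[
2\omega(\delta)\mu(E_z\geq E,\ \mc H)+C\sigma_z/\gamma(E).
\]
For $x>N/2$ we argue towards the left. Summing over $x$, and setting $s=\alpha+4-4/p$, we find
\[
\pi(E)\leq C_0\,\omega(\delta)\pi(E/3)+C_\delta N\sigma M^2E^{-s},
\]
with $C_0$ an absolute constant. Given $q>s$, choose $\delta$ such that $C_0\omega(\delta)\leq3^{-q}$. Iteration yields
\[
\pi(E)\leq C_q(M/E)^q+C_qN^{0.02}M^2E^{-s},\qquad E\geq M .
\]
As $\ms Z_x\leq C(1+E_x)^s$, a sum over dyadic $E\leq2NM$ bounds the left side of \eqref{eq:M2} by $CM^s+CN^{0.02}M^2\log N\lesssim N^{1/2}$. Taking $E=M^{60}$ gives \eqref{eq:M3}.
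\end{proof}

From now on the two theorems have the same proof.

\section{Local equilibrium}\label{sec:le}

Whenever a tame function enters a test field $\psi$, we first multiply it by a cutoff which equals one near $[-R,R]$ and vanishes outside $[-2R,2R]$ in each variable. It is then $\lesssim1$ everywhere, and nothing changes on $\mc G$. On $\{H\leq2NM\}\setminus\mc G$ the resulting errors are at most $N^{10}$. By \eqref{eq:M3} they are negligible in the expectations and time integrals below, and we omit them.

\subsection{Empirical measures}
Divide the chain into intervals $I$ of length between $k$ and $2k$, called \emph{cells}. Let $\tilde I$ be the set of sites within distance $2k$ of $I$, and let $\rho_I$ be the empirical measure of $(\eta_x)_{x\in\tilde I}$. For a function $F$ of three variables, write $F_x=F(\eta_x,\eta_{x+1},\eta_{x+2})$.

\begin{lemma}\label{lem:static}
There are functions $\ms D_I\geq1$ of $\eta$, with $\frac kN\sum_I\av{\ms D_I^2}\lesssim1$, such that the following holds on $\mc G$. For all tame $F$ and all intervals $\Gamma\subset\tilde I$,
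\begin{equation}\label{eq:D}
\Big|\sum_{x\in\Gamma}\big(F_x-\rho_I^{\otimes3}(F)\big)\Big|\lesssim\ms D_I|\Gamma|^{1/2}.
\end{equation}
Moreover, put $\ms W_I=|\rho_I(w)|+\ms D_Ik^{-1/2}$. For all tame $g$ and $0<T\lesssim1$,
\begin{equation}\label{eq:gibbs}
|\rho_I(g)-\nu_T(g)|\lesssim\ms W_I+|\rho_I(V)-\mathfrak e(T)| .
\end{equation}
\end{lemma}

\begin{proof}
For the uniform measure on permutations of $n$ objects, one has \cite{LY}
\[
\mathrm{Ent}(u^2)\leq C\,\frac{\log n}n\sum_{i<j}\mathrm E\big[(u^{i,j}-u)^2\big].
\]
Writing a transposition as a product of adjacent ones bounds the right side by $Cn^2\log n\sum_i\mathrm E[(u^{i,i+1}-u)^2]$. Let $h_I$ be the entropy of $f$ relative to its symmetrization over $\tilde I$. By \eqref{eq:hell},
\[
\frac kN\sum_Ih_I\leq C\,\frac{k^3\sigma}N\log N\leq C\log N .
\]

Take first $F(r)=e^{i\xi\cdot r}$, and let $S_\Gamma$ be the sum in \eqref{eq:D}, without the at most two terms which involve sites outside $\tilde I$. Under a uniform permutation of the values in $\tilde I$, the mean of $S_\Gamma$ is bounded. A transposition changes $S_\Gamma$ by a bounded amount. Revealing the relevant values one at a time, Azuma's inequality gives $\mathrm E\exp(|S_\Gamma|^2/(C|\Gamma|))\leq2$. By the entropy inequality, $\ms D_{I,\xi}=\max_\Gamma|S_\Gamma||\Gamma|^{-1/2}$ satisfies $\av{\ms D_{I,\xi}^2}\leq C(h_I+\log N)$.

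Next let $\phi$ be the real or imaginary part of $e^{i\xi\cdot r}$, multiplied by the cutoff, and let $S=\sum_{x\in I}\mc X_{x+1}\phi_x$. We have
\[
S^2=\sum_{x\in I}\mc X_{x+1}(\phi_xS)-\sum_{x\in I}\phi_x\mc X_{x+1}S .
\]
By \eqref{eq:stat}, $\av{S^2}\lesssim(\sigma k\av{S^2})^{1/2}+k(1+|\xi|)^2$. Hence $\av{S^2}\lesssim k(1+|\xi|)^2$. Let $S_{I,\xi}$ be the corresponding complex sum, and define
\[
\ms D_I=1+\sum_{\xi\in\frac\pi{2R}\bb Z^3}(1+|\xi|)^{-6}\big(\ms D_{I,\xi}+k^{-1/2}|S_{I,\xi}|\big).
\]
This variable has the stated second moment. Expanding a tame function, after cutoff, in a Fourier series proves \eqref{eq:D}, and also $|\sum_{x\in I}\mc X_{x+1}F_x|\lesssim\ms D_I\sqrt k$.

We apply both bounds to the identity
\begin{equation}\label{eq:Xid}
\mc X_{x+1}\big(\theta(\eta_x)\eta_{x+1}\big)=\theta(\eta_x)(w_x-w_{x+2})+\theta'(\eta_x)\eta_{x+1}(w_{x+2}-w_{x+1}).
\end{equation}
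Put $\hat T=\int rw(r)\rho_I(dr)$, which is almost surely positive and is $\lesssim1$ on $\mc G$. We obtain $|\rho_I(w\theta-\hat T\theta')|\lesssim\ms W_I$ for all tame $\theta$. Lemma \ref{lem:stein} then gives $|\rho_I(g)-\nu_{\hat T}(g)|\lesssim\ms W_I$. The case $g=V$ shows that $|\hat T-T|$ is bounded by the right side of \eqref{eq:gibbs}. The Lipschitz bound on $T\mapsto\nu_T(g)$ completes the proof.
\end{proof}

Outside $\mc G$ we set $\ms W_I=k^{-1/2}$.

\subsection{Replacement of products}
Let $g_1,g_2,g_3$ be tame. We consider the products
\[
\Pi_x=g_1(\eta_x)g_3(\eta_{x+1})\qquad\text{or}\qquad\Pi_x=g_1(\eta_x)g_2(\eta_{x+1})g_3(\eta_{x+2}).
\]
Write $\Pi_x=G_x\,g_3(\eta_{x+d})$ with $d\in\{1,2\}$. Terms which involve sites outside the chain are always left out.

Let $3\leq q\leq k$, and let $\Gamma\subset I$ be an interval of length between $q$ and $2q$. Let $\Gamma'$ consist of the $q$ sites following $\Gamma+d$, and let $\pi_z$ be the fraction of $\Gamma'$ strictly to the right of $z$. For any weights $h_x$, a telescopic sum gives
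\begin{equation}\label{eq:repl}
\sum_{x\in\Gamma}h_x\Pi_x=\Big(\sum_{x\in\Gamma}h_xG_x\Big)\frac1q\sum_{y\in\Gamma'}g_3(\eta_y)+\sum_zF^z,
\end{equation}
where
\[
F^z=\pi_z\Big(\sum_{x\in\Gamma,\ x+d\leq z}h_xG_x\Big)\big(g_3(\eta_z)-g_3(\eta_{z+1})\big).
\]
If $\Gamma'$ does not fit in the chain, we use the mirror formula, which moves $g_1$ to the left.

There are $O(q)$ nonzero terms $F^z$, and $F^z$ is odd under the exchange of $\eta_z$ and $\eta_{z+1}$. The sum over $x$ in $F^z$ does not depend on the triple $\{z,z+1,z+2\}$, or on the last triple if $z=N-1$. Suppose that $h$ has supremum and total variation at most one, and put
\[
\ms E_I=\big(|\rho_I(g_1)|+|\rho_I(g_3)|\big)\one_{\mc G}+\ms D_Iq^{-1/2}.
\]
By \eqref{eq:D}, summation by parts and \eqref{eq:prim}, on $\mc G$ we have
\begin{equation}\label{eq:sizes}
|\text{first term on the right of \eqref{eq:repl}}|\lesssim q\,\ms E_I^2,\qquad F^z=\dv\psi\ \text{ with }\ |\psi|\lesssim q\,\ms E_I .
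\end{equation}

\subsection{The amplitude of sound}
The Hamiltonian energy current is $-w_xw_{x+1}$, which on large scales is minus a square. A small current therefore forces sound waves to be small.

\begin{lemma}\label{lem:sound}
We have $\frac kN\sum_I\av{\ms W_I^2\one\{H\leq NM\}}\lesssim1/k$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth function of $H/(NM)$ with values in $[0,1]$, equal to one for $H\leq NM$ and to zero for $H\geq2NM$. Let $D=\sum_x\frac{x-1}{N-1}V_x$. The identity $\av{\mc L(\zeta D)}=0$ reads
\[
\frac1{N-1}\sum_x\av{\zeta w_xw_{x+1}}=\sum_x\av{\mc X_x(c_x\zeta\mc X_xD)}+\lambda\sum_{x\in\partial}\av{(T_x\partial_x-w_x)\partial_x(\zeta D)} .
\]
Since $c_x(\mc X_xD)^2\leq CN^{-2}\ms Z_x$, the first term on the right is $\lesssim N^{-0.74}$ by \eqref{eq:stat} and \eqref{eq:M2}. At the boundary,
\[
\partial_1(\zeta D)=\psi_1,\qquad\partial_N(\zeta D)=w_N+\psi_N,\qquad|\psi_x|\leq C|w_x|\one\{H\geq NM\}.
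\]
The term $w_N$ contributes $-J_N=O(\sigma)$. The terms $\psi_x$ contribute $\lesssim N^{-0.73}$, by \eqref{eq:stat} and \eqref{eq:M1}. So the left side is $\lesssim1/k$.

Put $X=\frac kN\sum_I\av{\zeta\ms W_I^2}$. Apply \eqref{eq:repl} with $\Pi_x=w_xw_{x+1}$, $\Gamma=I$, $q=k$ and $h=1$. By \eqref{eq:D}, its first term is at least $k\ms W_I^2/4$ minus an error $\lesssim\ms D_I^2$. The factor $\zeta$ is constant on orbits. Summing over all cells and using \eqref{eq:stat} and \eqref{eq:sizes}, we get
\[
\frac1N\Big|\sum\av{\zeta F^z}\Big|\lesssim\frac1N(\sigma Nk^2X)^{1/2}\leq(X/k)^{1/2}.
\]
Hence $X\lesssim1/k+(X/k)^{1/2}$, which proves the lemma.
\end{proof}

\subsection{The time window}
From now on $\bb P$ is the stationary law on $[0,t_*]$. There is an event $\Omega_0$, with $\bb P(\Omega_0)\to1$, on which
\begin{itemize}
\item $\Sigma\leq K/\log N$ and $\sup_tH\leq NM$;
\item $\eta(0)\in\mc G$, and the time spent outside $\mc G$ is at most $N^{-18}$;
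\item $\sum_Ik\ms D_I^2\lesssim N$ at time $0$, and
\end{itemize}
\begin{equation}\label{eq:window}
\begin{gathered}
\int\sum_Ik\ms D_I^2\,dt\lesssim N^2,\qquad\int\sum_Ik\ms W_I^2\,dt\lesssim N^{1.34},\\
\int\sum_x\ms Z_x\,dt\lesssim N^{2.5},\qquad\int(w_1^2+w_N^2)\,dt\lesssim N .
\end{gathered}
\end{equation}
Indeed, $\bb E[\Sigma_+]\leq\sigma t_*+1\leq CK/M$. The bound on $\sup_tH$ follows from \eqref{eq:M1}, \eqref{eq:lyap} and Doob's inequality. The other bounds follow from Markov's inequality and the estimates above.

We say that a bound holds \emph{with overwhelming probability} if the part of $\Omega_0$ on which it fails has probability at most $Ce^{-2K}$. Any $2^KN^C$ such bounds hold simultaneously with probability tending to one. In this way test functions can be chosen after the trajectory is known. In all our uses of \eqref{eq:path}, $\Psi$ is bounded on $\Omega_0$ by a power of $N$.

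Group the cells into consecutive \emph{blocks} $\Lambda_1,\dots,\Lambda_n$ of length of order $m$. Thus $n$ is of order $N^{0.27}$. A deterministic weight $h_x(t)$ on a block is \emph{admissible} if its supremum and its total variation in $x$ are at most one for each $t$. Cut the cells of $\Lambda_j$ into intervals $\Gamma$ as above. By \eqref{eq:sizes} and \eqref{eq:path}, with overwhelming probability,
\begin{equation}\label{eq:BG}
\Big|\int\sum_{x\in\Lambda_j}h_x\Pi_x\,dt\Big|\lesssim N^{0.01}q\,Y_j^{1/2}+Y_j,\qquad Y_j=\int\sum_{I\subset\Lambda_j}k\,\ms E_I^2\,dt .
\end{equation}

Take in particular $\Pi_x=w_xw_{x+1}$ and $q=k$. With the corresponding $Y_j$, define
\[
y_j=N^{0.01}\Big(k^2Y_j+\int\sum_{{\rm dist}(x,\Lambda_j)\leq1}\ms Z_x\,dt\Big)^{1/2}+Y_j .
\]
By \eqref{eq:window},
\begin{equation}\label{eq:y}
\Big(\sum_jy_j^2\Big)^{1/2}\lesssim N^{1.34}.
\end{equation}
Let $h$ be admissible, and let $\psi$ have only bulk components, located within distance one of $\Lambda_j$, with $\psi_x^2\leq C\ms Z_x$. By \eqref{eq:BG} and \eqref{eq:path}, with overwhelming probability,
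\begin{equation}\label{eq:curr}
\Big|\int\sum_{x\in\Lambda_j}h_xw_xw_{x+1}\,dt\Big|+\Big|\sum_x\int\psi_x\circ dB_x\Big|\lesssim y_j .
\end{equation}

\subsection{The temperature profile is frozen}
Let $e_j(t)$ be the average of $V_x$ over $\Lambda_j$. Let $\tau_j$ be the positive multiple of $1/N$ closest to $\mathfrak e^{-1}(e_j(0))$. On $\Omega_0$ we have $\tau_j\lesssim1$.

\begin{proposition}\label{prop:frozen}
With probability tending to one,
\begin{equation}\label{eq:H1}
\frac1n\sum_j|\tau_{j+1}-\tau_j|^2\lesssim N^{-0.52},
\end{equation}
and there are $\ms R_I(t)\geq\ms D_Ik^{-1/2}$ with $\int\sum_Ik\ms R_I^2\,dt\lesssim N^{1.485}$, such that
\begin{equation}\label{eq:frozen}
|\rho_I(g)-\nu_{\tau_j}(g)|\lesssim\ms R_I
\end{equation}
for all tame $g$, all $I\subset\Lambda_j$ and all times at which $\eta\in\mc G$.
\end{proposition}

\begin{proof}
Put $\ms G_j=k^{-1/2}\sum_{I\subset\Lambda_j\cup\Lambda_{j+1}}\ms D_I$. Then
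\begin{equation}\label{eq:G}
\frac1n\sum_j\ms G_j^2\leq C\,\frac{m^2}{k^3}\cdot\frac kN\sum_I\ms D_I^2,\qquad\frac{m^2}{k^3}=N^{-0.52}.
\end{equation}
We compare neighbouring cells by means of \eqref{eq:D}. On $\mc G$, for $I\subset\Lambda_j$ and for any interval $\Gamma\subset\Lambda_j$, this gives
\begin{equation}\label{eq:osc}
|e_{j+1}-e_j|+|\rho_I(V)-e_j|+\frac1m\Big|\sum_{x\in\Gamma}(V_x-e_j)\Big|\lesssim\ms G_j .
\end{equation}
At time $0$ we obtain \eqref{eq:H1}.

Fix $t$ with $\eta(t)\in\mc G$. Put $\delta_j=e_j(t)-e_j(0)$ and $\ms G_j'=\ms G_j(0)+\ms G_j(t)$. For $j<n$, let $u^j$ be the function which rises linearly from $0$ to $1$ along the bonds $(x,x+1)$, $x\in\Lambda_j$. Let $u=\delta_1+\sum_{j<n}(\delta_{j+1}-\delta_j)u^j$. By \eqref{eq:osc} and summation by parts,
\[
\Big|\sum_xu_x\big(V_x(t)-V_x(0)\big)-\sum_j|\Lambda_j|\delta_j^2\Big|\lesssim m\sum_j\ms G_j'\big(|\delta_j|+\ms G_j'\big).
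\]
On the other hand, apply \eqref{eq:sde} to $H$ and to each $\sum_xu^j_xV_x$. The bulk terms are bounded by \eqref{eq:curr}, with weights restricted to $[0,t]$. Also $|Q_x(t)|\lesssim N^{0.51}$, by \eqref{eq:path} and \eqref{eq:window}. Therefore
\[
\Big|\sum_xu_x\big(V_x(t)-V_x(0)\big)\Big|\lesssim\frac1m\sum_j\ms G_j'\,y_j+(|\delta_1|+|\delta_n|)N^{0.51}.
\]
Write $G(t)^2=n^{-1}\sum_j(\ms G_j')^2$. The last two displays and \eqref{eq:y} give
\[
\frac1n\sum_j\delta_j^2\lesssim G(t)^2+N^{-0.255}G(t)+N^{-0.71}.
\]
For each $t$ we used $O(n)$ bounds of overwhelming probability. By Fubini's theorem, with probability tending to one, the times at which one of them fails have measure at most $e^{-K}$ and can be neglected. By \eqref{eq:G}, the time average of $G(t)^2$ is $\lesssim N^{-0.52}$. So the time average of $n^{-1}\sum_j\delta_j^2$ is $\lesssim N^{-0.515}$. In view of \eqref{eq:gibbs} and \eqref{eq:osc}, we may take $\ms R_I=\ms W_I+\ms G_j+|\delta_j|$.
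\end{proof}

\section{Transmission of sound}\label{sec:wave}

\subsection{The test function}
For $x\in\Lambda_j$, let $\ms b_x$ be $\ms b(\tau_j)$ rounded down to a multiple of $1/N$. Let $\ms a_x$ equal $\ms a(\tau_j)$ at the first site of $\Lambda_j$, be linear between these sites, and be constant on $\Lambda_n$. Define travel times by $z_1=0$ and $z_{x+1}=z_x+\ms b_x/2$.

Fix $\chi\in C_c^\infty(0,1)$ with $\int\chi^2=1$. For signs $\epsilon_1,\dots,\epsilon_K$, put
\[
\chi_i(s)=\chi\Big(\frac{s-N/v_0}\ell-i\Big),\qquad\varphi_x(t)=\sum_{i=1}^K\epsilon_i\,\chi_i(t+z_x).
\]
The function $\varphi$ vanishes at $t=0$ and at $t=t_*$. On a given block and its adjacent sites, the data $(\varphi,\ms a,\ms b,\tau_j)$ take at most $2^KN^C$ values. So, with probability tending to one, all the bounds used below hold for the actual profile and for all signs. Stochastic integrals are defined for each deterministic value of the data and then evaluated at the actual value.

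Let $s_1=-1$ and $s_N=1$. For $x\in\partial$ define
\[
\beta_x^\pm=\sqrt{2\lambda T_x}\Big(\frac{1-\ms a_xw_x}2\pm\frac{s_x}{2\lambda}\Big),
\]
and set
\[
\ms M_i^\pm=\frac1{\sqrt\ell}\sum_{x\in\partial}\int_0^{t_*}\chi_i(t+z_x)\,\beta_x^\pm\,dB_x^\pm .
\]
The It\^o integral is forward for the sign $+$ and backward for the sign $-$.

\begin{proposition}\label{prop:wave}
With probability tending to one,
\[
\frac1K\sum_{i=1}^K|\ms M_i^++\ms M_i^-|\lesssim N^{-0.005}.
\]
\end{proposition}

\begin{proof}
Apply \eqref{eq:sde} to $\phi=\sum_x\varphi_x(\eta_x-\ms a_xV_x)$, which vanishes at both ends of the window. We have
\[
\mc A\phi=\varphi_{N-1}w_N-\varphi_2w_1-\sum_{x=2}^{N-1}(\varphi_{x+1}-\varphi_{x-1})w_x+\sum_{x=1}^{N-1}\nabla(\varphi\ms a)_x\,w_xw_{x+1},
\]
where $\nabla u_x=u_{x+1}-u_x$. The difference $\varphi_{x+1}-\varphi_{x-1}-\ms b_x\dot\varphi_x$ is $O(\ell^{-2})$ inside the blocks and $O(\ell^{-1})$ at their ends. By \eqref{eq:Bpm}, the boundary terms are
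\[
\sum_{x\in\partial}\Big(\int\varphi_x(1-\ms a_xw_x)\circ dU_x+s_x\int\varphi_xw_x\,dt\Big)=\sqrt\ell\sum_i\epsilon_i(\ms M_i^++\ms M_i^-).
\]
Up to an error $\lesssim Nn/\ell$, this quantity therefore equals $-(\mathrm I+\mathrm{II})$, where
\begin{align*}
\mathrm I&=\int\sum_x\nabla(\varphi\ms a)_x\,w_xw_{x+1}\,dt+\sum_{x=2}^{N-1}\int\sqrt{2c_x}\,\mc X_x\phi\circ dB_x,\\
\mathrm{II}&=\int\sum_x\dot\varphi_x\,(\eta_x-\ms a_xV_x-\ms b_xw_x)\,dt .
\end{align*}
We claim that $|\mathrm I|+|\mathrm{II}|\lesssim N^{1.485}/\ell$. Given this, choose $\epsilon_i$ to be the sign of $\ms M_i^++\ms M_i^-$. Since $K\ell=N$, the average in the statement is $\lesssim N^{0.485}\ell^{-1/2}\lesssim N^{-0.005}$.

\emph{The term $\mathrm I$.} Recall that $m\leq\ell$. On $\Lambda_j$ and its adjacent bonds, the supremum and the variation of $\nabla\varphi$ and $\nabla(\varphi\ms a)$ are therefore $\lesssim d_j$, where
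\[
d_j=\ell^{-1}+m^{-1}\big(|\tau_{j+1}-\tau_j|+|\tau_j-\tau_{j-1}|\big),
\]
with $\tau_0=\tau_1$ and $\tau_{n+1}=\tau_n$. The noise conserves volume and energy, so $c_x(\mc X_x\phi)^2\lesssim d_j^2\ms Z_x$ for $x\in\Lambda_j$. By \eqref{eq:H1}, $\sum_jd_j^2\lesssim n/\ell^2$. Hence \eqref{eq:curr} and \eqref{eq:y} give
\[
|\mathrm I|\lesssim\sum_jd_jy_j\lesssim\sqrt n\,N^{1.34}/\ell\lesssim N^{1.475}/\ell .
\]

\emph{The term $\mathrm{II}$.} On each block, $\ell\dot\varphi$ is a constant multiple of an admissible weight. Since $\int\dot\varphi_x\,dt=0$, we may subtract from the bracket any quantity which does not depend on time. For $x\in\Lambda_j$, with $\theta=\theta_{\tau_j}$ from Lemma \ref{lem:stein}, the bracket becomes
\begin{equation}\label{eq:three}
(w\theta-\tau_j\theta')(\eta_x)-\big(\ms a_x-\ms a(\tau_j)\big)\big(V_x-\mathfrak e(\tau_j)\big)+O(|w_x|/N).
\end{equation}
The last term contributes $\lesssim N/\ell$. By \eqref{eq:D} and Proposition \ref{prop:frozen}, the second term contributes
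\[
\lesssim\frac1\ell\int\sum_j\sum_{I\subset\Lambda_j}k\,|\tau_{j+1}-\tau_j|\,\ms R_I\,dt\lesssim\frac1\ell\big(N^{1.48}N^{1.485}\big)^{1/2}.
\]
For the first term, the sites $N-1$ and $N$ contribute $\lesssim N/\ell$. At the other sites, \eqref{eq:Xid} gives
\begin{align*}
(w\theta-\tau_j\theta')(\eta_x)={}&\mc X_{x+1}\big(\theta(\eta_x)\eta_{x+1}\big)+\theta(\eta_x)w_{x+2}\\
&+\theta'(\eta_x)(\eta_{x+1}w_{x+1}-\tau_j)-\theta'(\eta_x)\eta_{x+1}w_{x+2}.
\end{align*}
By \eqref{eq:path}, applied on each block, the term with $\mc X_{x+1}$ contributes
\[
\lesssim nN^{0.01}(Nm)^{1/2}/\ell\lesssim N^{1.145}/\ell .
\]
In each of the three products, both outer factors have mean zero under $\nu_{\tau_j}$. This is where the choice of $\ms a$ and $\ms b$ is used. Apply \eqref{eq:BG} with $q=N^{0.52}$. By \eqref{eq:frozen} we have $\ms E_I\lesssim\ms R_I+\ms D_Iq^{-1/2}$, so that $\sum_jY_j\lesssim N^{1.485}$. The products thus contribute
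\[
\lesssim\frac1\ell\Big(N^{0.01}q\,\big(nN^{1.485}\big)^{1/2}+N^{1.485}\Big)\lesssim\frac{N^{1.4075}+N^{1.485}}\ell .
\]
This proves the claim.
\end{proof}

\subsection{Quadratic variations}
The quadratic variation of $\ms M_i^\pm$ is
\[
v_i^\pm=\frac1\ell\sum_{x\in\partial}\int\chi_i^2(t+z_x)\,(\beta_x^\pm)^2\,dt .
\]

\begin{lemma}\label{lem:qv}
There is a constant $C_1$ such that, with probability tending to one, $v_i^\pm<C_1$ and $v_i^+-v_i^-=2(T_R-T_L)+o(1)$, uniformly in $i$.
\end{lemma}

\begin{proof}
Let $x\in\partial$ and $h=\chi_i^2(t+z_x)$. Apply \eqref{eq:path} with $\psi_x=h$ and with $\psi_x=hw_x$. With overwhelming probability,
\[
\Big|\int hw_x\,dt\Big|\leq C\sqrt{K\ell}=o(\ell)
\]
and
\[
\int h\big(w_x^2-T_xV''(\eta_x)\big)dt\leq C\Big(K+K\int hw_x^2\,dt\Big)^{1/2}.
\]
Since $T_xV''\leq w^2/2+C$, the second bound gives $\int hw_x^2\,dt\leq C\ell$. It remains to use $|\ms a_x|\leq C$ and the identity
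\[
(\beta_x^+)^2-(\beta_x^-)^2=2s_xT_x(1-\ms a_xw_x).\qedhere
\]
\end{proof}

\subsection{Conclusion}
The variables $\ms M_i^\pm$ depend on the profile only through $(\ms a_1,\ms a_N,z_N)$, which takes at most $N^C$ values. Fix one such value. Under $\bb P$, stop the martingale defining $\ms M_i^+$ when its quadratic variation reaches $C_1$. With the stopped quantities, put
\[
\mc E_i^+=\cos(\ms M_i^+)\,e^{v_i^+/2}.
\]
This is the final value of a martingale which starts at $1$ and is bounded by $e^{C_1/2}$. At each end of the chain the pulses have disjoint supports, so these $K$ martingales have zero mutual brackets. Hence $\prod_i(1+u(\mc E_i^+-1))$ has mean one for every $u\in\bb R$. Take $|u|$ small and use $\log(1+r)\geq r-r^2$ for $|r|\leq\frac12$. For each fixed $\delta>0$ we obtain $b_\delta>0$ such that
\begin{equation}\label{eq:lln}
\bb P\Big(\Big|\frac1K\sum_i\mc E_i^+-1\Big|>\delta\Big)\leq2e^{-b_\delta K}.
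\end{equation}

Define $\mc E_i^-$ in the same way, backward in time. It satisfies \eqref{eq:lln} with $\bb Q$ in place of $\bb P$. On $\Omega_0$ we have $d\bb P/d\bb Q\leq e^{K/\log N}$. After a union bound over $(\ms a_1,\ms a_N,z_N)$, both averages $K^{-1}\sum_i\mc E_i^\pm$ are thus within $\delta$ of $1$, with $\bb P$-probability tending to one.

By Lemma \ref{lem:qv}, with probability tending to one, no martingale is stopped. If $\eps_0(p)$ is small enough, the bound in Proposition \ref{prop:wave} tends to zero. Since the cosine is even and Lipschitz, these two results give
\[
\frac1K\sum_i\mc E_i^+=e^{T_R-T_L}\,\frac1K\sum_i\mc E_i^-+o(1).
\]
As $\delta$ is arbitrary, this forces $T_L=T_R$. Therefore \eqref{eq:hyp} fails for all large $N$, and Theorems \ref{theo} and \ref{theo2} are proved.\qed

\appendix

\section{The orbits of the noise}\label{app:orbit}

We prove Lemma \ref{lem:orbit}. Call the three coordinates $\eta_1,\eta_2,\eta_3$. Let $\bar\eta$ be their mean, $\xi_i=\eta_i-\bar\eta$, and let $E$ be their total energy. On a plane where $\bar\eta$ is fixed, $E$ is strictly convex with its minimum at $\xi=0$, and $\mc X$ vanishes only there. The orbits are thus the level curves of $E$. A transposition preserves $\bar\eta$ and $E$, and changes $\mc X$ into $-\mc X$.

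Since $V''(r)\asymp(1+|r|)^{p-2}$, we have
\begin{align*}
V(b)-V(a)-w(a)(b-a)&\asymp(1+|a|+|b|)^{p-2}(b-a)^2,\\
|w(b)-w(a)|&\asymp(1+|a|+|b|)^{p-2}|b-a| .
\end{align*}
Put $L=(1+E)^{1/p}\asymp1+\max_i|\eta_i|$. The first relation gives $E-3V(\bar\eta)\asymp L^{p-2}|\xi|^2$. So $|\xi|$ varies by a bounded factor along an orbit. Being convex, the orbit has length at most $C|\xi|$. By the second relation, applied to the largest and smallest coordinates, the speed is at least $C^{-1}L^{p-2}|\xi|$. Hence $P\leq CL^{2-p}$.

Suppose that the last assertion fails. Then there are $E_n\to\infty$, $\delta_n\to0$ and orbits of energy $E_n$ which spend a fraction of their period, bounded away from zero, in $\{V(\eta_i)\leq\delta_nE_n\}$. Divide the coordinates by $E_n^{1/p}$ and rescale time. Along a subsequence, the orbits converge to an orbit of energy one for the leading monomial of $V$. This limit meets $\{\eta_i=0\}$, so it is not a fixed point. It is a strictly convex curve, run at nonzero speed, which spends a positive time on the line $\eta_i=0$. This is impossible.\qed

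\section{Stein's equation}\label{app:stein}

We prove Lemma \ref{lem:stein}. Integration by parts gives
\begin{equation}\label{eq:ibp}
\nu_T\big((w\theta-T\theta')u\big)=T\,\nu_T(\theta u').
\end{equation}
In particular $\nu_T(w)=0$ and $\nu_T(rw)=T$. Since $v_0r^2\leq rw$, it also follows that $\nu_T(r^{2j})\leq C_jT^j$.

(1) Take
\[
\theta(r)=\frac1Te^{V(r)/T}\int_r^\infty\big(g-\nu_T(g)\big)e^{-V/T}.
\]
For fixed $T$, each derivative of $\theta$ grows at most polynomially, with a degree independent of $T$. Differentiating the equation $s+1$ times shows that $u=\theta^{(s)}$ solves
\[
-Tu''+wu'+(s+1)V''u=h_s,\qquad h_s=g^{(s+1)}-\sum_{i<s}\binom{s+1}iV^{(s+2-i)}\theta^{(i)}.
\]
Let $\Xi(r)=(L^2+r^2)^j$, with $j$ so large that $u/\Xi\to0$ at infinity, and with $L^2=C_jT+M^2$. We have $w\Xi'\geq0$, and $T\Xi''\leq v_0\Xi/2$ if $C_j$ is large. The maximum principle gives $|u|\leq2v_0^{-1}\Xi\sup(|h_s|/\Xi)$. By induction on $s$, the function $\theta$ is tame, uniformly as $T\to0$.

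By \eqref{eq:ibp},
\[
\partial_T\nu_T(g)=T^{-2}\Cov(g,V)=T^{-1}\nu_T(\theta w)=\nu_T(\theta').
\]
Moreover $\partial_T\theta$ is the solution associated with the tame function $\theta'$. This bounds both derivatives.

(2) We have $0\leq V\leq rw$, so $\mathfrak e(T)\leq T$. By \eqref{eq:ibp}, $\Cov(rw,V)=T^2$ and
\[
\Var(rw)=T\nu_T(rw+r^2V'')\leq CT^2,
\]
because $r^2V''\leq Crw$. By the Cauchy--Schwarz inequality, $\mathfrak e'(T)=T^{-2}\Var(V)\geq C^{-1}$.

(3) Put
\[
\ms a=\frac{\Cov(r,V)}{\Var(V)}=\frac{\partial_T\nu_T(r)}{\mathfrak e'(T)},\qquad\ms b=\frac{\Var(r-\ms aV)}T\leq\frac{\Var(r)}T\leq\frac1{v_0}.
\]
Parts (1) and (2) give $|\ms a'|\lesssim1$. The same proof with $M=1$ bounds $\ms a$ by a constant for $T\leq1$. For $T\geq1$, the Cauchy--Schwarz inequality gives $|\ms a|\leq CT^{-1/2}$. Finally, $\Cov(w,V)=0$ and $\Cov(w,r)=T$. So $g=r-\ms aV-\ms bw$ is uncorrelated with both $r$ and $V$. By \eqref{eq:ibp}, these two covariances equal $T\nu_T(\theta_T)$ and $T^2\nu_T(\theta_T')$.\qed

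\end{document}
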